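\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Expanders of the harmonic map flow without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the harmonic map heat flow from $\R^d$, $d\geq3$, into an arbitrary closed manifold. Every $0$-homogeneous map of locally finite energy is shown to be the initial datum of a selfsimilar expander which is smooth outside a set of codimension three. Among solutions obeying the local energy inequality and a necessary growth restriction, a homogeneous harmonic map has a unique evolution if and only if it is energy-minimising. We also remove the two structural conditions from the equivariant uniqueness theorem of Germain and Rupflin.
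\end{abstract}
\maketitle

\section{Introduction}

\subsection{The flow and its weak solutions}
Let $N\subset\R^m$ be a closed manifold with second fundamental form $\Gamma$. The Cauchy problem for the harmonic map heat flow is
\begin{equation}\label{HF}
\pa_tu-\Delta u=\Gamma(u)(\na u,\na u)\quad\text{on }\R^d\times(0,\infty),\qquad u(\cdot,0)=u_0 .
\end{equation}
Chen and Struwe \cite{CS} constructed global weak solutions for data of finite energy, and Coron \cite{Coron} found that weak solutions need not be unique if $d\geq3$. Struwe asked whether his monotonicity formula \cite{Struwe} restores uniqueness. It does not: there are equivariant counterexamples \cite{Hong,GR,GGM} and counterexamples with values in a hemisphere \cite{Li}. The basic mechanism is that a $0$-homogeneous harmonic map may either stay at rest or evolve as an \emph{expander} $u(x,t)=U(x/\sqrt t)$.

\subsection{Earlier work on expanders}
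Germain and Rupflin \cite{GR} treated equivariant maps into rotationally symmetric targets. They obtained an expander for all equivariant homogeneous data, and a non-constant one starting from any equator map which does not minimise energy in its equivariance class. When all equator maps do minimise, they proved uniqueness of equivariant expanders under two further conditions (C1), (C2) on the metric. Corotational maps into spheres are studied further in \cite{BB,GGM}.

Without symmetry, Deruelle and Lamm \cite{DL} constructed weak expanders for data that are Lipschitz and null-homotopic on $\Sp^{d-1}$, the target being a hypersurface. Their singular set has finite $(d-2)$-dimensional measure, and they leave open whether their solution moves when $u_0$ is harmonic. Smooth expanders exist for non-positively curved targets \cite{Der} and for small data \cite{GWY}. The closest result to ours is due to Li \cite{Li}. For maps into a regular ball or a closed hemisphere he constructs expanders which minimise a weighted energy, and which are non-trivial when $u_0$ is not energy-minimising. His construction rests on the J\"ager--Kaul maximum principle, which is not available for general targets.

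\subsection{Obtained results: arbitrary targets}
For every closed $N$, every $d\geq3$ and every homogeneous $u_0\in H^1_{loc}$ we construct an expander whose singular set has codimension at least three (Theorem~\ref{EXIST}). We then prove (Theorem~\ref{MAIN}) that for harmonic $u_0$ the following two statements are equivalent:
\begin{itemize}
\item The solution of \eqref{HF} is unique.
\item The map $u_0$ is energy-minimising.
\end{itemize}
Uniqueness is meant among all weak solutions, selfsimilar or not, that satisfy the local energy inequality and a growth condition of Tychonoff type. The map $u_0$ may be singular away from the origin.

On a bounded domain, an energy inequality forces a minimiser to stay at rest for trivial reasons. On $\R^d$ the energy is infinite, and energy may flow in from infinity. We control this by testing the minimality of $u_0$ against the restrictions of $u$ to cones in space-time. The outcome is a local Gaussian estimate (Theorem~\ref{UNIQ}) which does not require homogeneity.

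\subsection{Obtained results: uniqueness for all data}
In the equivariant setting we show that (C1) and (C2) are superfluous: expanders are unique for all data exactly when all equator maps minimise (Theorem~\ref{EQUI}). This form of the equivalence is false without symmetry. Proposition~\ref{CONJ} gives non-unique expanders for every target with conjugate points, including one that has no non-constant homogeneous harmonic maps.

\subsection{Related results and origin of the methods}
Minimising a weighted functional on large balls is Ilmanen's approach to expanders of the mean curvature flow \cite{Ilm}; see Ding \cite{Ding}, who relates their existence to the failure of a cone to minimise area. Our a priori bound is a weak form, valid up to the boundary, of the monotonicity of the quantity $V$ of \cite{GR}. A Pohozaev identity for smooth expanders appears in \cite{Der}. The scaling argument which detects non-minimising data comes from \cite{GR}, the passage to the limit by compactness of minimisers is also used in \cite{Li}, and delaying a solution in time is Coron's device \cite{Coron}. Theorem~\ref{UNIQ} is a nonlinear relative of Gaffney's estimate for the heat equation \cite{Gaffney}.

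\section{Statement of the results}

\subsection{The class of solutions}
Throughout, $d\geq3$. We write $e(u)=\frac12|\na u|^2$ and $E(u;\Omega)=\int_\Omega e(u)\,dx$. A \emph{weak solution} with datum $u_0\in H^1_{loc}(\R^d;N)$ is an $N$-valued map which belongs to $H^1(B_R\times(0,T))$ for all $R,T$, solves the equation in distributions, and has trace $u_0$ at $t=0$.

\begin{defi}
A weak solution is \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(i)] For all Lipschitz $\varphi\geq0$ with compact support in $\R^d\times[0,\infty)$,
\begin{equation}\label{EI}
\int_0^\infty\!\!\int\Big[\varphi|\pa_tu|^2-e(u)\pa_t\varphi+\la\pa_tu,\na\varphi\cdot\na u\ra\Big]dx\,dt\leq\int\varphi(\cdot,0)\,e(u_0)\,dx .
\end{equation}
\item[(ii)] For each $T>0$ there is $a>0$ such that
\begin{equation}\label{GROW}
\int_0^T\!\!\int_{B_R}|\pa_tu|^2\,dx\,dt\leq ae^{aR^2}\qquad\text{for all }R\geq1.
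\end{equation}
\end{enumerate}
It is \emph{suitable} if moreover, for almost every $t$ and all $Y\in C_c^\infty(\R^d;\R^d)$,
\begin{equation}\label{STAT}
\int\Big[\la\pa_iu,\pa_ju\ra\pa_iY^j-e(u)\dv Y+\la\pa_tu,Y\cdot\na u\ra\Big]dx=0 .
\end{equation}
\end{defi}

Conditions \eqref{EI} and \eqref{STAT} are the usual local energy inequality and stationarity condition, see \cite{Feldman,GGM}. Selfsimilar weak solutions satisfy \eqref{GROW} by scaling. In general \eqref{GROW} cannot be dropped: Tychonoff's solution of the heat equation \cite{Tych}, composed with a geodesic of $N$, is a smooth non-constant flow with constant initial datum.

A weakly harmonic map is always an admissible solution, constant in time. It is suitable precisely when it is a stationary harmonic map.

\subsection{Homogeneous maps and minimising properties}
We call $u_0\in H^1_{loc}(\R^d;N)$ \emph{homogeneous} if $u_0(x)=u_0(x/|x|)$. Such maps correspond to arbitrary elements of $H^1(\Sp^{d-1};N)$, and
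\begin{equation}\label{LAM}
E(u_0;B_\rho)=\frac{\Lambda\rho^{d-2}}{2(d-2)},\qquad\Lambda:=\int_{\Sp^{d-1}}|\na u_0|^2 .
\end{equation}
Besides $E$ we use the weighted energy
$$E_w(U;\Omega)=\int_\Omega e(U)\,w\,dy,\qquad w(y)=e^{|y|^2/4}.$$
Its critical points are the solutions of
\begin{equation}\label{EX}
\Delta U+\tfrac12\,y\cdot\na U+\Gamma(U)(\na U,\na U)=0,
\end{equation}
which is the equation for the profile of an expander.

A map is \emph{minimising in a ball} $B$ if $E(\cdot\,;B)$ cannot be lowered by an $N$-valued $H^1$ modification on a compact subset of $B$. It is \emph{energy-minimising} if this holds for every ball. The term \emph{$E_w$-minimising} is defined in the same way.

\subsection{Existence and uniqueness for arbitrary targets}

\begin{thm}\label{EXIST}
Let $N$ be closed and let $u_0\in H^1_{loc}(\R^d;N)$ be homogeneous. There is an $E_w$-minimising map $U$ such that $u(x,t)=U(x/\sqrt t)$ is a suitable solution with datum $u_0$. It has the following properties.
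\begin{enumerate}
\item[(i)] As $t\to0$, $u(t)\to u_0$ strongly in $H^1_{loc}$. For all $\rho,t>0$,
$$E(u(t);B_\rho)\leq E(u_0;B_\rho),\qquad\int_0^\infty\!\!\int_{B_\rho}|\pa_tu|^2\leq E(u_0;B_\rho).$$
Equality holds in \eqref{EI}, and $u$ satisfies Struwe's monotonicity formula \eqref{MON}.
\item[(ii)] $U$ is smooth outside a closed set of Hausdorff dimension at most $d-3$, which is discrete if $d=3$.
\item[(iii)] If $u_0$ is Lipschitz on $\Sp^{d-1}$, then outside a ball $U$ is smooth and $|\na U(y)|+|U(y)-u_0(y)|\leq C/|y|$.
\end{enumerate}
\end{thm}

The next result concerns data which need not be homogeneous.

\begin{thm}\label{UNIQ}
Let $u$ be a weak solution with datum $u_0$ which satisfies \eqref{EI}.
\begin{enumerate}
\item[(i)] If $u_0$ is minimising in $B_R(x_0)$, then for $0<\rho<R$ and $T>0$
\begin{equation}\label{GAUSS}
\int_0^T\!\!\int_{B_\rho(x_0)}|\pa_tu|^2\leq e^{-\frac{(R-\rho)^2}{2T}}\int_0^T\!\!\int_{B_R(x_0)}|\pa_tu|^2 .
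\end{equation}
\item[(ii)] If $u_0$ is energy-minimising and $u$ is admissible, then $u\equiv u_0$.
\item[(iii)] If $u_0$ is minimising in all balls of some fixed radius $r_0$, and if $\sup_{x_0}\int_0^T\int_{B_1(x_0)}|\pa_tu|^2<\infty$ for every $T$, then $u\equiv u_0$.
\end{enumerate}
\end{thm}

Together these theorems give our main result.

\begin{thm}\label{MAIN}
Let $N$ be closed and let $u_0\in H^1_{loc}(\R^d;N)$ be homogeneous. The following are equivalent.
\begin{enumerate}
\item[(a)] $u_0$ is energy-minimising.
\item[(b)] Every admissible solution with datum $u_0$ is constant in time.
\item[(c)] Every suitable selfsimilar solution with datum $u_0$ is constant in time.
\end{enumerate}
If $u_0$ is weakly harmonic but not energy-minimising, it is the datum of a continuum of admissible solutions. If $u_0$ is also stationary, these solutions are suitable and satisfy \eqref{MON}.
\end{thm}

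\begin{rem}
(1) The dimension $d-3$ in Theorem~\ref{EXIST} is optimal. The map $(x',x'')\mapsto x'/|x'|$ from $\R^3\times\R^{d-3}$ to $\Sp^2$ is energy-minimising, by \cite{BCL} and slicing. It is therefore its own only admissible evolution.

(2) The equator map $(x/|x|,0)$ into $\Sp^d$ is energy-minimising exactly when $d\geq7$ \cite{JK}. In these dimensions it has no other admissible evolution, equivariant or not. In particular, data which are smooth and null-homotopic on $\Sp^{d-1}$ need not have a smooth admissible expander.

(3) For $d=3$ and $N=\Sp^2$, the classification in \cite{BCL} shows that a homogeneous harmonic map has a unique admissible evolution if and only if it is constant or equal to $Ox/|x|$ with $O\in O(3)$.

(4) Our non-uniqueness statement concerns homogeneous data on $\R^d$. We do not treat bounded domains, for which see \cite{Li} in the case of hemispheres.
\end{rem}

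\subsection{The equivariant setting}
As in \cite{GR}, let $N$ be compact with metric $ds^2+g^2(s)d\omega^2$, where $g^2$ is smooth and periodic and has only non-degenerate critical points. Let $\chi:\Sp^{d-1}\to\Sp^{n-1}$ be an eigenmap with $|\na\chi|^2=k>0$, and put $F=\frac k2g^2$. The map $(h(|x|),\chi(x/|x|))$ has energy
$$|\Sp^{d-1}|\int_0^R\Big[\tfrac12h'^2+\frac{F(h)}{r^2}\Big]r^{d-1}dr$$
in $B_R$. Equivariant expanders correspond to \emph{profiles}, that is, solutions of
\begin{equation}\label{ODE}
h''+\Big(\frac{d-1}r+\frac r2\Big)h'=\frac{F'(h)}{r^2}\quad\text{on }(0,\infty),\qquad\int_0^1h'^2r^{d-1}dr<\infty .
\end{equation}
The initial datum is determined by $h(\infty)=\lim_{r\to\infty}h(r)$. An \emph{equator} is a local maximum $s^\star$ of $F$. It is \emph{$\chi$-energy-minimising} if $h\equiv s^\star$ minimises the above energy subject to $h(R)=s^\star$. By scaling, this does not depend on $R$.

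\begin{thm}\label{EQUI}
Every $s\in\R$ is the limit $h(\infty)$ of exactly one profile if and only if every equator is $\chi$-energy-minimising.
\end{thm}

In \cite[Theorem 2.3]{GR} uniqueness is obtained under two more assumptions. Condition (C1) asks that the minimum of $F''$ between two consecutive local minima of $F$ be attained at the equator. Condition (C2) asks that $F''\geq d-1$ at each positive local minimum of $F$. For $g=1+\eps\cos s$ with small $\eps$, for instance, (C2) fails, although the equators are minimising by Hardy's inequality.

\begin{prop}\label{CONJ}
Let $N$ be a closed manifold with conjugate points. Then there is a homogeneous map, smooth and null-homotopic on $\Sp^{d-1}$, which is the datum of two different suitable selfsimilar solutions.
\end{prop}

This applies to a torus of revolution $N$. If $d=3$, a homogeneous weakly harmonic map into this torus restricts to a harmonic map on $\Sp^2$. The restriction is smooth and weakly conformal \cite{Helein}, hence constant. So all homogeneous harmonic maps are minimising here, and yet expanders are not unique.

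\medskip
\noindent\textbf{Notation.} Repeated indices are summed, $Y\cdot\na u=Y^j\pa_ju$, and $G_t(x)=(4\pi t)^{-d/2}e^{-|x|^2/4t}$.

\section{Preliminaries}

\subsection{Minimisers of weighted energies}
For a smooth weight $a>0$, the functional $\int a\,e(U)$ is the Dirichlet energy of the metric $a^{2/(d-2)}dy^2$. The following standard results therefore apply to its local minimisers with values in $N$.

\begin{thm}\label{CLASS}
\begin{enumerate}
\item[(i)] \emph{(\cite{Luck}, see also \cite[\S2.9]{Simon})} A sequence of local minimisers with locally bounded energy has a subsequence converging strongly in $H^1_{loc}$ to a local minimiser.
\item[(ii)] \emph{(\cite{SU})} A local minimiser is smooth outside a closed set of dimension at most $d-3$, which is discrete if $d=3$.
\item[(iii)] \emph{(\cite{SU,Schoen})} Let $a$ and $1/a$ range over a bounded subset of $C^\infty(\overline B_1)$. There are $\eps_0,C>0$ such that any minimiser with $E(U;B_1)\leq\eps_0$ is smooth near $0$ and satisfies $|\na U(0)|^2\leq CE(U;B_1)$.
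\end{enumerate}
\end{thm}

\subsection{Inner variations}
Let $U\in H^1_{loc}(\R^d;N)$ and $Y\in C_c^\infty(\R^d;\R^d)$, and let $\Phi_\eps$ be the flow of $Y/w$. Changing variables and using $\na w=\frac12yw$, we see that on a ball containing the support of $Y$ the derivative of $E_w(U\circ\Phi_\eps)$ at $\eps=0$ is
\begin{equation}\label{INNER}
I_U(Y)=\int\Big[\la\pa_iU,\pa_jU\ra\pa_iY^j-e(U)\dv Y-\tfrac12\la y\cdot\na U,Y\cdot\na U\ra\Big]dy .
\end{equation}
In polar coordinates $y=r\omega$, set
$$A(r)=\int_{\Sp^{d-1}}|r\pa_rU|^2d\omega,\qquad B(r)=\int_{\Sp^{d-1}}|\na_\omega U|^2d\omega .$$
For a radial field $Y=\zeta(r)y$ we have $\pa_iY^j=\zeta\delta_{ij}+r\zeta'\omega_i\omega_j$, so that
$$2I_U(Y)=\int_0^\infty\big[-(d-2)\zeta(A+B)+r\zeta'(A-B)-r^2\zeta A\big]r^{d-3}dr .$$
In terms of $\xi=r^{d-2}\zeta$ this becomes
\begin{equation}\label{RADIAL}
2I_U(Y)=\int_0^\infty\Big[\xi'(A-B)-\Big(\frac{2(d-2)}r+r\Big)\xi A\Big]dr .
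\end{equation}

\section{The variational approach: proof of Theorem~\ref{EXIST}}

\subsection{The problem on a ball}
For $R>0$ let $U_R$ minimise $E_w(\cdot\,;B_R)$ among all maps in $H^1_{loc}(\R^d;N)$ which equal $u_0$ outside $B_R$. This class contains $u_0$, so the direct method provides a minimiser. The weighted energy of $U_R$ may be very large, but its unweighted energy is controlled.

\begin{lemma}\label{APRIORI}
For all $R,\rho>0$ the map $U=U_R$ satisfies
\begin{equation}\label{BOUNDS}
\begin{gathered}
E(U;B_\rho)\leq E(u_0;B_\rho),\qquad\int_{\R^d}\frac{|y\cdot\na U|^2}{|y|^{d-2}}\,dy\leq\Lambda,\\
\int_{B_\rho}|U-u_0|^2dy\leq E(u_0;B_\rho).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=\zeta(r)y$, where $\zeta\geq0$ is smooth, compactly supported and constant near $0$. We allow the support of $Y$ to extend beyond $B_R$. For $\eps\geq0$ the map $\Phi_\eps$ moves each point outwards along its ray. Since $u_0$ is homogeneous, $U_R\circ\Phi_\eps$ still equals $u_0$ outside $B_R$, and is thus a competitor. Hence $I_{U_R}(Y)\geq0$. By mollification, \eqref{RADIAL} is non-negative also when $\zeta$ is merely Lipschitz.

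Fix $L>\max(\rho,R)$. Take $\xi=\min\{1,(r/\rho)^{d-2}\}$ on $[0,L]$ and $\xi=(L+1-r)_+$ for $r\geq L$. For $r>R$ we have $A=0$ and $B=\Lambda$, so the interval $(L,L+1)$ contributes $\Lambda$ to \eqref{RADIAL}. On $(0,\rho)$ we have $\xi'=(d-2)\xi/r$, so the integrand is at most $-(d-2)\rho^{2-d}r^{d-3}(A+B)$. On $(\rho,L)$ it is at most $-rA$. Therefore
$$(d-2)\rho^{2-d}\int_{B_\rho}|\na U_R|^2dy+\int_\rho^\infty rA\,dr\leq\Lambda .$$
In view of \eqref{LAM} this gives the first bound. Letting $\rho\to0$ gives $\int_0^\infty rA\,dr\leq\Lambda$, which is the second. Finally, integrating along rays,
$$\|U_R(r\,\cdot)-u_0\|_{L^2(\Sp^{d-1})}\leq\int_r^\infty A^{1/2}\frac{ds}s\leq\Lambda^{1/2}\Big(\int_r^\infty\frac{ds}{s^3}\Big)^{1/2}=\Big(\frac\Lambda{2r^2}\Big)^{1/2}.$$
Squaring and integrating against $r^{d-1}dr$ yields the third bound.
\end{proof}

\subsection{Passage to the limit and proof of (ii)}
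By Lemma~\ref{APRIORI}, Theorem~\ref{CLASS}(i) and a diagonal argument, a sequence $U_{R_j}$ with $R_j\to\infty$ converges strongly in $H^1_{loc}$ to an $E_w$-minimising map $U$. This map inherits \eqref{BOUNDS}, solves \eqref{EX} weakly, and satisfies $I_U(Y)=0$ for all $Y$. Statement (ii) is Theorem~\ref{CLASS}(ii).

\subsection{Proof of (i)}
Let $u(x,t)=U(x/\sqrt t)$, so that
\begin{equation}\label{SELF}
x\cdot\na u=-2t\,\pa_tu .
\end{equation}
Rescaling the first and third bounds in \eqref{BOUNDS} gives
$$E(u(t);B_\rho)\leq E(u_0;B_\rho),\qquad\int_{B_\rho}|u(t)-u_0|^2dx\leq tE(u_0;B_\rho).$$
Thus $u(t)\to u_0$ weakly in $H^1(B_\rho)$, and then strongly because of the energy bound. By Fubini's theorem and the second bound,
\begin{align*}
\int_0^\infty\!\!\int_{B_\rho}|\pa_tu|^2dx\,dt&=\frac14\int_{\R^d}|y\cdot\na U|^2\int_0^{\rho^2/|y|^2}t^{\frac d2-2}dt\,dy\\
&=\frac{\rho^{d-2}}{2(d-2)}\int_{\R^d}\frac{|y\cdot\na U|^2}{|y|^{d-2}}dy\leq E(u_0;B_\rho).
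\end{align*}
Hence $u$ is a weak solution with datum $u_0$ and satisfies \eqref{GROW}. By \eqref{SELF}, the identity $I_U=0$ is \eqref{STAT} at $t=1$. By scaling, \eqref{STAT} holds for every $t>0$.

For $\varphi\in C_c^\infty(\R^d)$, the function
$$t\mapsto\int\varphi\,e(u(t))\,dx=t^{\frac{d-2}2}\int\varphi(\sqrt t\,y)\,e(U)\,dy$$
is smooth for $t>0$, with derivative $\frac1{2t}\int((d-2)\varphi+x\cdot\na\varphi)\,e(u)\,dx$. On the other hand, \eqref{STAT} with $Y=\varphi x/2t$ and \eqref{SELF} give
$$\frac1{2t}\int\big((d-2)\varphi+x\cdot\na\varphi\big)e(u)\,dx=-\int\big[\varphi|\pa_tu|^2+\la\pa_tu,\na\varphi\cdot\na u\ra\big]dx .$$
Allowing $\varphi$ to depend on $t$, we obtain
\begin{equation}\label{EID}
\frac d{dt}\int\varphi\,e(u)\,dx=\int\big[e(u)\pa_t\varphi-\varphi|\pa_tu|^2-\la\pa_tu,\na\varphi\cdot\na u\ra\big]dx .
\end{equation}
Integration in time and the strong convergence at $t=0$ give \eqref{EI} with equality, first for smooth and then for Lipschitz $\varphi$. So $u$ is suitable.

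Since the energy grows polynomially, we may take $\varphi=(t_0-t)G_{t_0-t}(x-x_0)$ in \eqref{EID} and $Y=\na\varphi$ in \eqref{STAT}. Subtracting the two identities gives Struwe's formula
\begin{equation}\label{MON}
\frac d{dt}\int\varphi\,e(u)\,dx=-\int\varphi\,\Big|\pa_tu-\frac{(x-x_0)\cdot\na u}{2(t_0-t)}\Big|^2dx,\qquad0<t<t_0,
\end{equation}
and $\int\varphi\,e(u)\,dx$ is continuous at $t=0$.

\subsection{Proof of (iii)}
Now $|\na u_0|\leq C/|x|$. Let $|y|\geq1$, $\frac12\leq t\leq1$ and $0<\rho\leq1$. Applying \eqref{MON} with $x_0=y$ and $t_0=t+\rho^2$, we get
\begin{equation}\label{MORREY}
\rho^{2-d}\int_{B_\rho(y)}|\na u(t)|^2dx\leq C\int\frac{G_{t_0}(x-y)}{|x|^2}\,dx\leq\frac C{|y|^2}.
\end{equation}
First take $t=1$ and $\rho=1/|y|$. The weights $z\mapsto w(y+\rho z)/w(y)$ and their reciprocals are bounded in $C^\infty(\overline B_1)$, uniformly in $y$. For large $|y|$, Theorem~\ref{CLASS}(iii) shows that $U$ is smooth near $y$ and that $\rho^2|\na U(y)|^2\leq C/|y|^2$. That is, $|\na U(y)|\leq C$.

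Consequently, for large $|y|$, the map $u$ is smooth with uniformly bounded gradient on $Q=B_1(y)\times[\frac12,1]$. Differentiating \eqref{HF}, we see that $\na u$ solves a linear parabolic system on $Q$, with principal part $\pa_t-\Delta$ and bounded coefficients. Interior estimates and \eqref{MORREY} with $\rho=1$ give
$$|\na u(y,1)|+|\na^2u(y,1)|\leq C\|\na u\|_{L^2(Q)}\leq C/|y| .$$
By \eqref{HF} and \eqref{SELF}, $|\pa_rU|\leq C/r^2$. So $U$ converges along rays at the rate $C/r$. The limit is $u_0$, because $u(t)\to u_0$ in $L^2_{loc}$. \qed

\section{The energy approach: proofs of Theorems~\ref{UNIQ} and~\ref{MAIN}}

\subsection{Stopping the flow}
The proof of \eqref{GAUSS} uses only \eqref{EI}, and not the equation. This allows us to freeze the solution at time $T$.

\begin{lemma}\label{STOP}
For almost every $T>0$, the map $\tilde u(x,t)=u(x,\min(t,T))$ is locally $H^1$ and satisfies \eqref{EI}.
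\end{lemma}

\begin{proof}
Let $T$ be a Lebesgue point of $t\mapsto u(t)\in H^1(B_j)$, in the $L^2$ sense, for every integer $j$. Then $\tilde u$ is locally $H^1$. In \eqref{EI}, multiply $\varphi$ by the continuous function of $t$ which is $1$ on $[0,T]$, affine on $[T,T+\eps]$ and $0$ afterwards. Letting $\eps\to0$ gives
\begin{multline*}
\int_0^T\!\!\int\Big[\varphi|\pa_tu|^2-e(u)\pa_t\varphi+\la\pa_tu,\na\varphi\cdot\na u\ra\Big]+\int\varphi(\cdot,T)e(u(T))\\
\leq\int\varphi(\cdot,0)e(u_0).
\end{multline*}
The last term on the left equals $-\int_T^\infty\int e(\tilde u)\pa_t\varphi$, and $\pa_t\tilde u=0$ for $t>T$.
\end{proof}

\subsection{Proof of Theorem~\ref{UNIQ}(i)}
We may assume that $x_0=0$. Both sides of \eqref{GAUSS} are continuous in $T$, so we may also assume that $T$ is as in Lemma~\ref{STOP}. Extend $\tilde u$ by $u_0$ for $t<0$; the extension lies in $H^1_{loc}(\R^{d+1};N)$. For $c>0$ define
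$$v_s(x)=\tilde u(x,s-c|x|),\qquad D(s)=\iint_{\{t+c|x|<s\}}|\pa_t\tilde u|^2dx\,dt .$$
The shear $(x,s)\mapsto(x,s-c|x|)$ is bi-Lipschitz and preserves volume. Hence, for almost every $s>0$, the map $v_s$ belongs to $H^1_{loc}(\R^d;N)$, equals $u_0$ outside $B_{s/c}$, and satisfies
\begin{equation}\label{SLICE}
e(v_s)=\Big[e(\tilde u)-c\la\pa_t\tilde u,\pa_r\tilde u\ra+\frac{c^2}2|\pa_t\tilde u|^2\Big](x,s-c|x|).
\end{equation}
Moreover $D$ is locally absolutely continuous, with
$$D'(s)=\int_{B_{s/c}}|\pa_t\tilde u|^2(x,s-c|x|)\,dx .$$

Let $\eta\geq0$ be continuous with compact support in $(0,cR)$. We test \eqref{EI} for $\tilde u$ with
$$\varphi(x,t)=\int_{t+c|x|}^\infty\eta(s)\,ds,$$
for which $\pa_t\varphi=-\eta(t+c|x|)$ and $\na\varphi=-c\,\eta(t+c|x|)\,x/|x|$. By \eqref{SLICE} and Fubini's theorem, the inequality reads
$$\int\eta(s)\Big[D(s)+E(v_s;B_{s/c})-\frac{c^2}2D'(s)\Big]ds\leq\int\eta(s)\,E(u_0;B_{s/c})\,ds .$$
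Since $u_0$ is minimising in $B_R$, we have $E(v_s;B_{s/c})\geq E(u_0;B_{s/c})$ for almost every $s\in(0,cR)$. As $\eta$ is arbitrary,
$$D\leq\frac{c^2}2D'\qquad\text{almost everywhere on }(0,cR).$$
Thus $e^{-2s/c^2}D(s)$ is non-decreasing on $[0,cR]$.

Choose $c=2T/(R-\rho)$, $s_1=T+c\rho$ and $s_2=cR$, so that $s_2-s_1=T$. Then
$$\int_0^T\!\!\int_{B_\rho}|\pa_tu|^2\leq D(s_1)\leq e^{-2T/c^2}D(s_2)\leq e^{-2T/c^2}\int_0^T\!\!\int_{B_R}|\pa_tu|^2 .$$
Since $2T/c^2=(R-\rho)^2/2T$, this is \eqref{GAUSS}. \qed

\subsection{Proof of Theorem~\ref{UNIQ}(ii) and (iii)}
Suppose that $u(t)=u_0$ for $t\leq T$. Then $u(\cdot,T+\cdot)$ again satisfies \eqref{EI} with datum $u_0$, as one sees by extending test functions to earlier times independently of $t$. It therefore suffices to prove that $\pa_tu=0$ on an initial interval whose length does not shrink when the argument is repeated.

For (ii), fix $T_*>0$ and let $a$ be the corresponding constant in \eqref{GROW}. If $T\leq T_*$ and $T<1/(2a)$, letting $R\to\infty$ in \eqref{GAUSS} gives $\pa_tu=0$ for $t<T$. Finitely many such steps reach $T_*$.

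For (iii), let $M(T)=\sup_{x_0}\int_0^T\int_{B_{r_0/2}(x_0)}|\pa_tu|^2$, which is finite. A ball of radius $r_0$ is covered by $C_d$ balls of radius $r_0/2$, so \eqref{GAUSS} gives
$$M(T)\leq C_d\,e^{-r_0^2/8T}M(T).$$
Hence $M(T)=0$ for some $T=T(d,r_0)>0$. \qed

\subsection{Proof of Theorem~\ref{MAIN}}
That (a) implies (b) is Theorem~\ref{UNIQ}(ii), and (b) clearly implies (c).

Assume (c). The map $U$ of Theorem~\ref{EXIST} then equals $u_0$, so $u_0$ is $E_w$-minimising. Let $v$ agree with $u_0$ outside a compact subset of $B_R$. Comparing $u_0$ with $v(\cdot/\lambda)$ and using homogeneity, we get
$$\int_{B_R}\big[e(v)-e(u_0)\big]e^{\lambda^2|x|^2/4}dx\geq0\qquad\text{for all }\lambda>0.$$
Letting $\lambda\to0$ proves (a).

Finally, let $u_0$ be weakly harmonic and not energy-minimising. By what we have just shown, the solution $u$ of Theorem~\ref{EXIST} has $u(t)\neq u_0$ for all $t>0$. For $\sigma\geq0$ put $u^\sigma(t)=u_0$ if $t\leq\sigma$, and $u^\sigma(t)=u(t-\sigma)$ if $t>\sigma$. These maps are pairwise distinct. They are continuous in time with values in $H^1_{loc}$, and they satisfy the equation and \eqref{EID} on both sides of $t=\sigma$. They also satisfy \eqref{GROW}, so they are admissible. If $u_0$ is stationary, then \eqref{STAT} holds on both sides as well, and \eqref{MON} follows as before. \qed

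\section{The ODE approach: proof of Theorem~\ref{EQUI}}

By \cite[Theorem 2.3(i)]{GR}, every $s$ is the limit of some profile. By \cite[Theorem 2.2]{GR}, an equator which is not $\chi$-energy-minimising is the limit of a non-constant profile, in addition to the constant one. Neither result assumes (C1) or (C2). It remains to prove uniqueness when all equators are minimising.

\subsection{Asymptotic behaviour}
Let $h$ be a profile. Then $(r^{d-1}e^{r^2/4}h')'=r^{d-3}e^{r^2/4}F'(h)$, and $F'$ is bounded. So $r^{d-1}h'$ has a limit at $0$, which vanishes because the energy is finite. Thus
\begin{equation}\label{INT}
h'(r)=r^{1-d}e^{-r^2/4}\int_0^r\rho^{d-3}e^{\rho^2/4}F'(h(\rho))\,d\rho .
\end{equation}
It follows that $rh'$ is bounded and that $h'=O(r^{-3})$ at infinity. The limit $s=h(\infty)$ therefore exists. By l'H\^opital's rule $r^3h'\to2F'(s)$, whence
\begin{equation}\label{ASY}
r^2(s-h(r))\to F'(s)\qquad\text{as }r\to\infty .
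\end{equation}
As in \cite{GR}, we use the bounded quantity $V=\frac12r^2h'^2-F(h)$, which satisfies
\begin{equation}\label{VPRIME}
V'=-\big((d-2)r+\tfrac12r^3\big)h'^2 .
\end{equation}
If $h$ is not constant, then $h'$ vanishes on no interval, and $V$ is strictly decreasing.

\subsection{Profiles are monotone}

\begin{lemma}\label{AVOID}
Let $s^\star$ be a $\chi$-energy-minimising equator and let $h$ be a non-constant profile. Then $h(R)\neq s^\star$ for all $R\in(0,\infty]$.
\end{lemma}

\begin{proof}
Adding a constant to $F$, we may assume that $F(s^\star)=0$. Let
$$J(R)=\int_0^R\Big[\tfrac12h'^2+\frac{F(h)}{r^2}\Big]r^{d-1}dr .$$
Integrating $(r^{d-2}V)'$ with the help of \eqref{VPRIME} gives
\begin{equation}\label{POH}
(d-2)J(R)=-R^{d-2}V(R)-\frac12\int_0^Rr^{d+1}h'^2dr .
\end{equation}
If $h(R)=s^\star$ for a finite $R$, then $V(R)\geq0$. So $J(R)<0$, which contradicts minimality.

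Suppose that $h(\infty)=s^\star$. We have $|F'(h)|\leq C|h-s^\star|$. By \eqref{INT}, a bound $h-s^\star=O(r^{-j})$ therefore implies $h'=O(r^{-j-3})$, and so $h-s^\star=O(r^{-j-2})$. Starting from $j=0$, we find that $h-s^\star$ and $h'$ decay faster than any power. By \eqref{POH}, $J(R)$ tends to a negative limit. Joining $h(R)$ to $s^\star$ affinely on $[R,R+1]$ costs $O(R^{d-1}|h(R)-s^\star|^2)$, which tends to zero. This again contradicts minimality.
\end{proof}

\begin{lemma}\label{MONO}
Assume that all equators are $\chi$-energy-minimising, and let $h$ be a non-constant profile with limit $s$. Then $s$ lies strictly between two consecutive equators and differs from the minimum $s_0$ of $F$ between them. The function $h'$ has no zeros, and $h\to s_0$, $rh'\to0$ as $r\to0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{AVOID}, $h$ maps $(0,\infty]$ into an open interval $(s_-,s_+)$ bounded by consecutive equators. The only critical point of $F$ in this interval is $s_0$. The function $H(\tau)=h(e^\tau)$ solves
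\begin{equation}\label{LOG}
\ddot H+\big(d-2+\tfrac12e^{2\tau}\big)\dot H=F'(H).
\end{equation}
On $(-\infty,0)$ the function $\dot H$ is square integrable, by \eqref{VPRIME}. It is also bounded there, and by \eqref{LOG} so are its first two derivatives. Hence $\dot H$ and $\ddot H$ tend to zero as $\tau\to-\infty$, and so does $F'(H)$. The critical points of $F$ are isolated, so $h(0+)$ exists and belongs to $\{s_-,s_0,s_+\}$.

Since $V$ is strictly decreasing, $F(h(r))>F(h(0+))$ for all $r\in(0,\infty]$. This excludes the local maxima $s_\pm$. Thus $h(0+)=s_0$, and $h\neq s_0$ on $(0,\infty]$. It follows that $F'(h)$ has a fixed strict sign, and by \eqref{INT} so does $h'$.
\end{proof}

\subsection{Comparison of two profiles}
Assume that all equators are minimising. If $F'(s)=0$, Lemma~\ref{MONO} shows that the constant is the only profile with limit $s$.

Otherwise we may suppose, after replacing $F$ by $F(-\,\cdot)$ if necessary, that $F'(s)>0$. By Lemma~\ref{MONO}, any two profiles $h_1,h_2$ with limit $s$ are increasing diffeomorphisms of $(0,\infty)$ onto the same interval $(s_0,s)$. We compare them at equal heights. Let $r_i(z)$ be the inverse of $h_i$, and let $Q_i(z)=r_ih_i'(r_i)>0$. By \eqref{LOG}, with primes now denoting $d/dz$,
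$$(\log r_i)'=\frac1{Q_i},\qquad\big(\tfrac12Q_i^2\big)'=F'(z)-\big(d-2+\tfrac12r_i^2\big)Q_i .$$
The differences $\delta=\log(r_1/r_2)$ and $P=\frac12(Q_1^2-Q_2^2)$ therefore satisfy
$$\delta'=-\frac{Q_1-Q_2}{Q_1Q_2},\qquad P'=-\big(d-2+\tfrac12r_1^2\big)(Q_1-Q_2)-\tfrac12(r_1^2-r_2^2)Q_2 .$$

We claim that $\delta P\leq0$ everywhere. If not, then after exchanging the indices if necessary, $\delta$ and $P$ are both positive at some $z_0$. Wherever both are positive, both are decreasing. Hence $P\geq P(z_0)>0$ on $(s_0,z_0]$. This is impossible, because $Q_i\to0$ as $z\to s_0$.

Since $Q_1-Q_2$ has the sign of $P$, the claim gives $\delta\delta'\geq0$. So $\delta^2$ is non-decreasing. By \eqref{ASY}, both functions $r_i^2(z)(s-z)$ tend to $F'(s)>0$ as $z\to s$, and therefore $\delta\to0$. We conclude that $\delta\equiv0$, that is, $h_1=h_2$. \qed

\section{Targets with conjugate points: proof of Proposition~\ref{CONJ}}

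By assumption there are a unit speed geodesic $\gamma:\R\to N$ and a smooth, compactly supported vector field $Z$ along $\gamma$ with negative index form:
$$\int_\R j<0,\qquad j:=|Z'|^2-\la R^N(Z,\gamma')\gamma',Z\ra .$$
Let $f(x)=x_1/|x|$ and $\Psi=G_1*f$. Then $\Psi(0)=0$. Also $\pa_1\Psi>0$ everywhere, because $\pa_1f>0$ almost everywhere. The function $\Psi(x/\sqrt t)$ solves the heat equation and tends to $f$ in $H^1_{loc}$ as $t\to0$. Hence, for $\lambda>0$, the map $U_\lambda=\gamma(\lambda\Psi)$ is the profile of a smooth, suitable expander with datum $u_0=\gamma(\lambda f)$. This datum is smooth and null-homotopic on $\Sp^{d-1}$.

Fix $\eta\in C_c^\infty(\R^d)$ with $\eta(0)\neq0$. The second variation of $E_w$ at $U_\lambda$ in the direction $\eta Z(\lambda\Psi)$ is
$$\int\Big[|\na\eta|^2|Z|^2+2\lambda\eta\,\na\eta\cdot\na\Psi\,\la Z,Z'\ra+\lambda^2\eta^2|\na\Psi|^2j\Big]w\,dy,$$
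where $Z$, $Z'$ and $j$ are evaluated at $\lambda\Psi$. The integrand is supported in a set of measure $O(1/\lambda)$, so the first two terms contribute $O(1)$ as $\lambda\to\infty$. The function
$$\mu(\tau)=\int_{\{\Psi=\tau\}}\eta^2|\na\Psi|\,w\,d\mathcal H^{d-1}$$
is continuous, and $\mu(0)>0$. By the coarea formula, the third term equals
$$\lambda^2\int j(\lambda\tau)\mu(\tau)\,d\tau=\lambda\Big(\mu(0)\int_\R j+o(1)\Big).$$
For large $\lambda$ the second variation is thus negative, and $U_\lambda$ is not $E_w$-minimising. The expander which Theorem~\ref{EXIST} provides for the same datum is therefore a different one. \qed

\begin{thebibliography}{99}
\bibitem{BB} P. Biernat and P. Bizo\'n, \emph{Shrinkers, expanders, and the unique continuation beyond generic blowup in the heat flow for harmonic maps between spheres}, Nonlinearity 24 (2011), 2211--2228.
\bibitem{BCL} H. Brezis, J.-M. Coron and E. Lieb, \emph{Harmonic maps with defects}, Comm. Math. Phys. 107 (1986), 649--705.
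\bibitem{CS} Y. Chen and M. Struwe, \emph{Existence and partial regularity results for the heat flow for harmonic maps}, Math. Z. 201 (1989), 83--103.
\bibitem{Coron} J.-M. Coron, \emph{Nonuniqueness for the heat flow of harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 335--344.
\bibitem{Der} A. Deruelle, \emph{A relative entropy for expanders of the harmonic map flow}, arXiv:1807.00140.
\bibitem{DL} A. Deruelle and T. Lamm, \emph{Existence of expanders of the harmonic map flow}, arXiv:1801.08012.
\bibitem{Ding} Q. Ding, \emph{Minimal cones and self-expanding solutions for mean curvature flows}, Math. Ann. 376 (2020), 359--405.
\bibitem{Feldman} M. Feldman, \emph{Partial regularity for harmonic maps of evolution into spheres}, Comm. Partial Differential Equations 19 (1994), 761--790.
\bibitem{Gaffney} M. Gaffney, \emph{The conservation property of the heat equation on Riemannian manifolds}, Comm. Pure Appl. Math. 12 (1959), 1--11.
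\bibitem{GWY} Z. Geng, C. Wang and J. Yu, \emph{On forward self-similar heat flow of harmonic maps}, arXiv:2409.19909.
\bibitem{GGM} P. Germain, T.-E. Ghoul and H. Miura, \emph{On uniqueness for the harmonic map heat flow in supercritical dimensions}, Comm. Pure Appl. Math. 70 (2017), 2247--2299.
\bibitem{GR} P. Germain and M. Rupflin, \emph{Selfsimilar expanders of the harmonic map flow}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 743--773; arXiv:1010.6259.
\bibitem{Helein} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.
\bibitem{Hong} M.-C. Hong, \emph{Some new examples for nonuniqueness of the evolution problem of harmonic maps}, Comm. Anal. Geom. 6 (1998), 809--818.
\bibitem{Ilm} T. Ilmanen, \emph{Lectures on mean curvature flow and related equations}, Trieste, 1995; arXiv:2601.21952.
\bibitem{JK} W. J\"ager and H. Kaul, \emph{Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems}, J. Reine Angew. Math. 343 (1983), 146--161.
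\bibitem{Li} X. Li, \emph{Existence of expanding harmonic map flows to hemispheres}, arXiv:2602.08932.
\bibitem{Luck} S. Luckhaus, \emph{Partial H\"older continuity for minima of certain energies among maps into a Riemannian manifold}, Indiana Univ. Math. J. 37 (1988), 349--367.
\bibitem{Schoen} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, in: Seminar on nonlinear partial differential equations, MSRI Publ. 2, Springer, 1984, 321--358.
\bibitem{SU} R. Schoen and K. Uhlenbeck, \emph{A regularity theory for harmonic maps}, J. Differential Geom. 17 (1982), 307--335.
\bibitem{Simon} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.
\bibitem{Struwe} M. Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. 28 (1988), 485--502.
\bibitem{Tych} A. Tychonoff, \emph{Th\'eor\`emes d'unicit\'e pour l'\'equation de la chaleur}, Mat. Sb. 42 (1935), 199--216.
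\end{thebibliography}
\end{document}
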